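\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Scal}{\mathrm{Scal}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
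\DeclareMathOperator{\dv}{div}

\title[Uniqueness of tangent cones]{Uniqueness of tangent cones outside codimension five for spaces with bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study tangent cones at non-isolated singularities of Einstein metrics, and of metrics with a two-sided Ricci bound.

Let $X$ be a non-collapsed limit of $n$-manifolds with bounded Ricci curvature. We show that, outside a set of Hausdorff dimension at most $n-5$, every singular point of $X$ has a unique tangent cone, of the form $\R^{n-4}\times\R^4/\Gamma$. Outside the same set, the singular set is a countable union of biLipschitz images of subsets of $\R^{n-4}$. In general dimension, both statements were known only up to a set of zero $(n-4)$-dimensional measure.

The proof is based on a {\L}ojasiewicz inequality for the volume ratio near any cone $\R^k\times C(Y)$ with $Y$ smooth. It also applies to lower strata, and to $\RCD$ spaces that have bounded Ricci curvature off a set of codimension greater than two.
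\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about a singular solution of a geometric PDE is whether its blow-up at a point depends on the sequence of scales. In this paper we study this question for Einstein metrics, and for metrics with bounded Ricci curvature, at singularities that need not be isolated.

Consider a pointed Gromov--Hausdorff limit of complete Riemannian manifolds
\begin{equation}\label{eq:limit}
(M_i^n,g_i,p_i)\to(X,\d,p_\infty),\qquad |\Ric(g_i)|\leq n-1,\qquad \inf_i\vol(B_1(p_i))>0.
\end{equation}
By Cheeger--Colding \cite{CC96,CC97}, all tangent cones of $X$ are metric cones. The singular set $\mathcal S$, where they are not Euclidean, is closed, and it has dimension at most $n-4$ by Cheeger--Naber \cite{CN15}. Jiang--Naber \cite{JN} proved that $\mathcal S$ is rectifiable, and that the tangent cone is unique at $\mathcal H^{n-4}$-almost every point. These results leave open the possibility that uniqueness fails on a set of the same dimension as $\mathcal S$. Our main result rules this out, with a gain of one full dimension.

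\begin{theorem}\label{thm:main}
Let $n\geq5$ be an integer, and let $X$ be as in \eqref{eq:limit}. There is a set $Z\subset X$ with $\dim_{\mathrm H}Z\leq n-5$ for which the following hold.
\begin{enumerate}
\item Every $x\in\mathcal S\setminus Z$ has a unique tangent cone. It is isometric to $\R^{n-4}\times\R^4/\Gamma$, where $\Gamma\subset O(4)$ is a nontrivial finite group acting freely on $\mathbb S^3$.
\item For such $x$ and every $\beta>0$, the pointed Gromov--Hausdorff distance between $(\overline B_r(x),r^{-1}\d,x)$ and the unit ball of this cone is $O(|\log r|^{-\beta})$ as $r\to0$.
\item For every $\varepsilon>0$, the set $\mathcal S\setminus Z$ is a countable union of sets that are $(1+\varepsilon)$-biLipschitz to subsets of $\R^{n-4}$.
\end{enumerate}
\end{theorem}

The bound $n-5$ in this statement is optimal. Indeed, by B\"ohm \cite{Bohm} the non-flat cone $\R^{n-5}\times C(\mathbb S^2\times\mathbb S^2)$ is a limit of Ricci flat manifolds.

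Uniqueness of tangent cones with a smooth cross-section was proved for Einstein metrics by Cheeger--Tian \cite{CT} under an integrability assumption, and by Colding--Minicozzi \cite{CM} in general. Donaldson--Sun \cite{DS} proved uniqueness at all points of limits of polarized K\"ahler--Einstein manifolds, using algebraic geometry. The work closest to ours is that of Huang--Ozuch \cite{HO}. For $n=5$ they prove item (1), and a biLipschitz description of $\mathcal S$, outside a countable set. Their method is an isolation theorem for spherical $4$-orbifolds. In higher dimensions it applies at a point once \emph{all} tangent cones there are known to split $\R^{n-5}$. We do not use their theorem. To our knowledge, for $n\geq6$ Theorem \ref{thm:main} is new even when the $g_i$ are Ricci flat.

Theorem \ref{thm:main} is the analogue, for two-sided bounds and for the top stratum, of conjectures made under a lower Ricci bound by Colding--Naber \cite{CoN} and Naber \cite[Conjectures 2.7 and 2.16]{Naber}. Under a lower bound alone, counterexamples concerning the dimension of the set of points with mixed tangent cones have recently been announced in \cite{Mixed}.
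\smallskip

Our argument does not need a smooth approximation of $X$. It uses the upper Ricci bound only through the following $\varepsilon$-regularity property.

\begin{setting}\label{setting}
The space $(X,\d,\Hn)$ is $\RCD(-K,n)$, and there are constants $\varepsilon_0>0$ and $C_p$, $p<\infty$, with the following property. If $r\leq\varepsilon_0$ and $\Hn(B_r(x))\geq(1-\varepsilon_0)\omega_nr^n$, then $B_{\varepsilon_0r}(x)$ is a Riemannian manifold with $|\Ric|\leq K$ almost everywhere. Moreover, after rescaling to $r=1$, this ball has harmonic coordinates in which $\frac12\delta_{ij}\leq g_{ij}\leq2\delta_{ij}$ and $\|g_{ij}\|_{W^{2,p}}\leq C_p$ for all $p<\infty$.
\end{setting}

The limits \eqref{eq:limit} are of this type, by Anderson \cite{Anderson} and volume convergence \cite{CC97}. Given a tangent cone $\R^k\times C(Y)$, we say that $Y$ is \emph{smooth} if all points outside $\R^k\times\{o\}$ are regular. In Setting \ref{setting}, $Y$ is then a closed Einstein manifold, and the blow-ups converge in $C^{1,\alpha}$ away from $\R^k\times\{o\}$. We put
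\[
\A_k:=\{x\in X:\ \text{every tangent cone at $x$ of the form $\R^k\times C(Y)$ has $Y$ smooth}\}.
\]
Nothing is assumed about the tangent cones at $x$ that do not split $\R^k$.

\begin{theorem}\label{thm:general}
Let $X$ be as in Setting \ref{setting}, and let $1\leq k\leq n-3$. Outside a set of Hausdorff dimension at most $k-1$, every point of $\A_k$ has a unique tangent cone, and this cone splits $\R^k$.
\end{theorem}

No integrability of $Y$ is required. For instance, suppose that $X$ is as in \eqref{eq:limit} and $n\geq6$. Points of volume density greater than $\frac12$ belong to $\A_{n-5}$, since a singular point of $Y^4$ would produce an iterated tangent cone $\R^{n-4}\times\R^4/\Gamma$ of density at most $\frac12$. Among such points, uniqueness can therefore fail only in codimension six.

Antonelli--Sz\'ekelyhidi \cite[Theorem 1.4]{AS} recently described the regular set of an $\RCD$ space that has bounded Ricci curvature away from a set of codimension greater than two. Their estimates place these spaces in Setting \ref{setting}, and we obtain the following information on the singular set.

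\begin{theorem}\label{thm:RCD}
Let $n\geq5$, and let $(X,\d,\Hn)$ be an $\RCD(-K,n)$ space. Let $\Sigma\subset X$ be closed, of Assouad codimension greater than $2$ in the sense of \cite{AS}. Assume that $X\setminus\Sigma$ is a smooth Riemannian manifold with $|\Ric|\leq K$. Then tangent cones are unique outside a set of dimension at most $n-4$. If $X\setminus\Sigma$ is orientable, or if $\Sigma$ has Assouad codimension greater than $3$, then all the conclusions of Theorem \ref{thm:main} hold.
\end{theorem}

Let us describe the proof. Uniqueness at $x$ follows if the volume ratio approaches the density at $x$ fast enough. Such a rate would come from a {\L}ojasiewicz inequality, bounding their difference by a power $\gamma>\frac12$ of the drop of the volume ratio across one scale. We do not prove an inequality of this kind at a single point. Instead, Theorem \ref{thm:Loj} gives one in which the drop is the largest among $k+1$ points in general position. Consequently, at each scale, the points where the one-point inequality fails cannot contain $k+1$ points in general position. Outside a set of dimension $k-1$, the one-point inequality then holds for a positive proportion of the scales, and this turns out to be enough.

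Several ingredients have precedents. Simon \cite{Simon95} applied the {\L}ojasiewicz inequality on slices of almost translation invariant solutions in his work on rectifiability. Colding--Minicozzi \cite{CM} compared a monotone quantity with an Einstein--Hilbert type functional when $k=0$. Lemmas \ref{lem:Poisson} and \ref{lem:Gram} are versions of the Poisson regularization and sharp cone splitting of Cheeger--Jiang--Naber \cite{CJN}, and the covering count in Section \ref{sec:decay} follows Cheeger--Naber \cite{CN13}. The treatment of the Gram matrix, through the positivity in Bochner's formula combined with conservation laws, is inspired by \cite[Section 3]{AS}.
\smallskip

We do not show that $Z$ can be taken to be closed. In particular, we do not settle the question, raised in \cite{HO}, of whether Einstein limits of any dimension are orbifolds outside codimension five. Our method also leaves the following open.

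\begin{question}
Let $n\geq6$ and let $X$ be as in \eqref{eq:limit}. If one tangent cone at $x$ is $\R^{n-4}\times\R^4/\Gamma$, is it the only one?
\end{question}

\section{Volume pinching and the Gram defect}

\subsection{Preliminaries}
In this section $(X,\d,\Hn)$ is any $\RCD(-K,n)$ space, scaled so that $0\leq K\leq1$. Let $\V(x,r)$ be $\Hn(B_r(x))$ divided by the volume of the $r$-ball in the model space with Ricci curvature $-K$. It is nonincreasing in $r$, and as $r\to0$ it tends to the density $\Theta(x)\leq1$. We put
\[
W(x,r):=\Theta(x)-\V(x,r),\qquad e(x,r):=\V(x,r)-\V(x,100r)+r^2.
\]
Both quantities tend to zero with $r$. Our results are local, so we work in a bounded region, where $\V(x,r)\geq v>0$ for $r\leq100$. In this section the constants depend on $n$ and $v$. Integrals over subsets of $X$ are with respect to $\Hn$.

We use the calculus of \cite{Gigli}, localized as in \cite[Section 2]{GV}, and the cutoff functions with bounded Laplacian from \cite[Lemma 3.1]{MN}. From \cite{DPG} we use volume convergence, the fact that tangent cones are metric cones, and the identity $\tr\Hess=\Delta$. We also use from \cite{DPG} that the set of points at which no tangent cone splits $\R^k$ has dimension at most $k-1$.

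Suppose that $e(x,r)\leq E\leq1$, and rescale so that $r=1$. The space is then $\RCD(-E,n)$, and $\Hn(B_s(x))=\V(x,1)\omega_ns^n+O(E)$ for $1\leq s\leq100$. Set $\rho:=\frac12\d(x,\cdot)^2$. If $\chi(t)$ is smooth, constant for $t\leq\frac12$ and zero for $t\geq5000$, then the layer-cake formula gives
\begin{equation}\label{eq:radial}
\int\chi(\rho)=\V(x,1)\int_{\R^n}\chi(|z|^2/2)\,\d z+O(E),
\end{equation}
with a constant that also depends on $\chi$.

\subsection{Approximating the squared distance}
The next lemma goes back to \cite{CC96}. What matters for us is that its errors are linear in $E$.

\begin{lemma}\label{lem:Poisson}
Suppose that $e(x,r)\leq E$, with $E$ small, and rescale so that $r=1$. There is a function $F$ on $B_{30}(x)$ such that $\Delta F=n$, $|F|+|\nabla F|\leq C$, and
\[
\int_{B_{30}(x)}\Big(|F-\rho|+|\nabla(F-\rho)|+\big||\nabla F|^2-2F\big|\Big)\leq CE.
\]
In particular $|F-\rho|\leq CE^{1/(n+1)}$ on $B_{20}(x)$.
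\end{lemma}

\begin{proof}
By Laplacian comparison, $(n+CE)\Hn-\mathbf\Delta\rho$ is a nonnegative measure on $B_{100}(x)$. Test it against a cutoff $\chi(\rho)\geq0$ that equals one on $B_{50}(x)$. Since $|\nabla\rho|^2=2\rho$, the result is
\[
\int\big(n\chi(\rho)+2\rho\chi'(\rho)\big)+O(E).
\]
This is $O(E)$ by \eqref{eq:radial}, as the corresponding Euclidean integral vanishes. So $n\Hn-\mathbf\Delta\rho$ has total variation at most $CE$ on $B_{50}(x)$.

Solve $\Delta F=n$ with $F-\rho\in W^{1,2}_0(B_{40}(x))$. The Sobolev constant of this problem is controlled, because $B_{50}(x)\setminus B_{45}(x)$ has a definite volume. Stampacchia's estimate for measure data bounds $\|F-\rho\|_{W^{1,1}}$ by a multiple of the total variation of $\mathbf\Delta(F-\rho)$, hence by $CE$; see \cite[Appendix B]{AS} for a proof in $\RCD$ spaces. Moser iteration and the interior gradient estimate \cite{Jiang} bound $F$ and $\nabla F$. Using $|\nabla\rho|^2=2\rho$ again, we get the bound for $|\nabla F|^2-2F$. The last claim follows from the $L^1$ and Lipschitz bounds.
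\end{proof}

If $\Delta\phi=nc_\phi$ and $\Delta\psi=nc_\psi$ for constants $c_\phi,c_\psi$, we define
\[
T_\phi:=\Hess\phi-c_\phi g,\qquad Q(\phi,\psi):=\langle\nabla\phi,\nabla\psi\rangle-c_\phi\psi-c_\psi\phi.
\]
The tensor $T_\phi$ is trace-free. On an $\RCD(-E,n)$ space, the product rule and the improved Bochner inequality give
\begin{equation}\label{eq:Bochner}
\begin{aligned}
\nabla Q(\phi,\psi)&=T_\phi(\nabla\psi)+T_\psi(\nabla\phi),\\
\mathbf\Delta Q(\phi,\phi)&\geq2\big(|T_\phi|^2-E|\nabla\phi|^2\big)\Hn.
\end{aligned}
\end{equation}
To points $x_0,\dots,x_M$ we associate the matrix
\[
m_{ab}:=\tfrac12\big(\d(x_0,x_a)^2+\d(x_0,x_b)^2-\d(x_a,x_b)^2\big),\qquad1\leq a,b\leq M.
\]
In Euclidean space this is the Gram matrix of the vectors $x_a-x_0$.

\begin{lemma}\label{lem:Gram}
Let $x_0,\dots,x_M$ have mutual distances at most $r$, and suppose that $E:=\max_ie(x_i,r)$ is small. Rescale so that $r=1$, let $F_i$ be the function of Lemma \ref{lem:Poisson} centered at $x_i$, and put $B:=B_8(x_0)$.
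\begin{enumerate}
\item If $\overline Q_{ij}$ is the mean of $Q(F_i,F_j)$ on $B$, then
\[
\int_B|T_{F_i}|^2+\int_B|Q(F_i,F_j)-\overline Q_{ij}|^2+|\mathbf\Delta Q(F_i,F_j)|(B)\leq CE.
\]
\item The mean of $\langle\nabla(F_0-F_a),\nabla(F_0-F_b)\rangle$ on $B$ is $m_{ab}+O(E^{1/(2n+2)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Bochner}, the matrix of measures
\[
\nu_{ij}:=\mathbf\Delta Q(F_i,F_j)+2E\langle\nabla F_i,\nabla F_j\rangle\Hn
\]
is positive semidefinite, and $\nu_{ii}\geq2|T_{F_i}|^2\Hn$. Since $\|Q(F_i,F_i)\|_{L^1}\leq CE$, testing against a cutoff with bounded Laplacian gives $\nu_{ii}(B)\leq CE$. Semidefiniteness then gives $|\nu_{ij}|(B)\leq CE$. The first line of \eqref{eq:Bochner} and the Poincar\'e inequality complete the proof of (1).

Let $\rho_i:=\frac12\d(x_i,\cdot)^2$. By (1) and Lemma \ref{lem:Poisson}, the function $\langle\nabla\rho_i,\nabla\rho_j\rangle-\rho_i-\rho_j$ is within $C\sqrt E$ of $\overline Q_{ij}$ in $L^1(B)$. On $B_s(x_i)$ this function equals $-\frac12\d(x_i,x_j)^2+O(s)$. Therefore
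\[
\overline Q_{ij}=-\tfrac12\d(x_i,x_j)^2+O(s+s^{-n}\sqrt E).
\]
Take $s=E^{1/(2n+2)}$. The function in (2) is $Q(F_0-F_a,F_0-F_b)$, so (2) follows by bilinearity.
\end{proof}

\subsection{Independent points}

\begin{definition}
The points $x_0,\dots,x_k$ are \emph{$\sigma$-independent at scale $r$} if their mutual distances are at most $r$ and $\det(m_{ab})\geq\sigma r^{2k}$.
\end{definition}

This determinant is a multiple of the Cayley--Menger determinant. In particular it does not depend on the order of the points.

\begin{lemma}\label{lem:thin}
Let $1\leq k\leq n$ and $0<\tau<1$. There is $\sigma=\sigma(n,v,\tau)>0$ with the following property. Suppose that $A\subset X$ has diameter at most $r$, that $e(\cdot,r)\leq\sigma$ on $A$, and that no $k+1$ points of $A$ are $\sigma$-independent at scale $r$. Then $A$ is a union of at most $(5/\tau)^{k-1}$ sets of diameter at most $\tau r$.
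\end{lemma}

\begin{proof}
Rescale so that $r=1$, and put $M:=\lfloor(5/\tau)^{k-1}\rfloor$. If the claim fails along a sequence $\sigma\to0$, we find points $x_0,\dots,x_M\in A$ with mutual distances in $[\tau/2,1]$. Along a subsequence their matrices $(m_{ab})$ converge. The limit is positive semidefinite by Lemma \ref{lem:Gram}(2), and its principal $k\times k$ minors vanish. So it has rank at most $k-1$, and the limiting distances are those of $M+1$ points in a closed unit ball of $\R^{k-1}$. Such a ball contains at most $(1+4/\tau)^{k-1}<M+1$ points that are $\tau/2$-separated, a contradiction.
\end{proof}

\section{A {\L}ojasiewicz inequality near cylindrical cones}

From now on $X$ is as in Setting \ref{setting}, $1\leq k\leq n-3$, and $l:=n-k-1$. This section is devoted to the following estimate.

\begin{theorem}\label{thm:Loj}
For every $x\in\A_k$ there is $\gamma_0(x)\in(\frac12,1]$ with the following property. Given $0<\gamma<\gamma_0(x)$ and $\sigma>0$, there is $C=C(X,x,\gamma,\sigma)$ such that
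\[
W(x,r)\leq C\max_{0\leq i\leq k}e(x_i,r)^\gamma
\]
whenever $r\leq1$ and $x_0=x,x_1,\dots,x_k$ are $\sigma$-independent at scale $r$. If $Y$ has constant curvature for all tangent cones $\R^k\times C(Y)$ at $x$, we can take $\gamma_0(x)=1$.
\end{theorem}

\subsection{Strategy and first reductions}
Put $E:=\max_ie(x_i,r)$. The independent points give approximations $u$ and $F$ of the linear coordinates and of the radial function on a cone $\R^k\times C(Y)$, with errors of size $\sqrt E$. To obtain an exponent larger than $\frac12$, we must show that these first order errors do not affect the volume. There are three steps.
\begin{enumerate}
\item We average the errors over the level sets of $(u,F)$. Up to $O(E)$, the averages are harmonic functions on $\R^n$ that vanish at the origin.
\item At a smaller scale $\theta$, we compare the volume ratio with the Einstein--Hilbert functional of those level sets that lie in the regular set. To these we apply the {\L}ojasiewicz inequality for closed manifolds.
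\item By (1), the first order error in (2) is close to a polynomial in $\theta$ with no constant term. We cancel it by combining several values of $\theta$.
\end{enumerate}

Since $W\leq1$, we may assume that $E$ is as small as we like; note that $r^2\leq E$. Constants may now depend on $X$, $x$ and $\sigma$, while $N$ denotes large integers depending only on $n$. We rescale so that $r=1$, let $F_i$ and $B$ be as in Lemma \ref{lem:Gram}, and put $F:=F_0$. The indices $a,b$ run from $1$ to $k$, and repeated indices are summed.

Fix a smooth function $\chi_0\geq0$, supported in $(1,2)$ and not identically zero. Consider the Gram matrix of the $\nabla(F_0-F_a)$, averaged with the weight $\chi_0(F)$. It is bounded and positive semidefinite, and by Lemma \ref{lem:Gram} its determinant is at least $\sigma/2$. Hence there are harmonic functions $u^1,\dots,u^k$, which are linear combinations of $1$ and the $F_0-F_a$ with bounded coefficients, such that the functions
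\[
Q_{ab}:=\langle\nabla u^a,\nabla u^b\rangle-\delta_{ab},\qquad Q_a:=\langle\nabla u^a,\nabla F\rangle-u^a,\qquad Q_0:=|\nabla F|^2-2F
\]
satisfy
\begin{equation}\label{eq:normal}
\int_B\chi_0(F)Q_{ab}=\int_B\chi_0(F)Q_a=0.
\end{equation}
We write $Q$ for the collection of all these functions, and $T$ for the collection of the tensors $T_F$, $T_{u^a}$. Lemmas \ref{lem:Poisson} and \ref{lem:Gram} give $|Q|\leq C$ and
\begin{equation}\label{eq:basic}
\int_B\big(|Q_0|+|Q|^2+|T|^2\big)+|\mathbf\Delta Q|(B)\leq CE.
\end{equation}

\subsection{The averaged defect}
A \emph{profile} is a smooth function $\psi(y,t)$ on $\R^k\times\R$, bounded together with all its derivatives, that vanishes for $t\geq18$. It defines a function $\psi(u,F)$ with compact support in $B$, which we also denote by $\psi$. It also defines the $O(n-k)$-invariant function
\[
\hat\psi(z):=\psi(y,|z|^2/2),\qquad z=(y,\xi)\in\R^k\times\R^{n-k}.
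\]
Conversely, every smooth invariant function $f$ supported in $B_{11/2}(0)$ equals $\hat\psi$ for a profile $\psi$. This profile can be chosen to depend linearly on $f$, with each $C^m$ norm bounded by finitely many derivatives of $f$. This follows from Whitney's theorem on even functions \cite{Whitney} and Seeley's extension operator \cite{Seeley}.

The choice of $\psi$ does not matter to the order that we need. Indeed,
\[
0\leq|\nabla F-u^a\nabla u^a|^2=2F-|u|^2+O(|Q|).
\]
If $\hat\psi=0$, then $\psi$ vanishes on $\{2t\geq|y|^2\}$, and Taylor's formula in $t$ gives
\begin{equation}\label{eq:ambiguity}
|\psi(u,F)|\leq C\|\psi\|_{C^2}|Q|^2.
\end{equation}

\begin{lemma}\label{lem:harmonic}
There are harmonic functions $h_{ab},h_a$ on $B_5(0)\subset\R^n$, bounded by $C\sqrt E$, such that every profile $\psi$ vanishing for $t\geq12$ satisfies
\begin{equation}\label{eq:push}
\Big|\int\psi Q_{ab}-\int_{\R^n}\hat\psi h_{ab}\Big|+\Big|\int\psi Q_a-\int_{\R^n}\hat\psi h_a\Big|\leq CE\|\psi\|_{C^N}.
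\end{equation}
Moreover $|h_{ab}(0)|+|h_a(0)|+|\nabla h_a(0)|\leq CE$.
\end{lemma}

\begin{proof}
\emph{Step 1: construction.} Let $Q_*$ be one of the $Q_{ab}$ or $Q_a$. Given $f\in C_c^\infty(B_{11/2}(0))$, let $\psi$ be the chosen profile of its $O(n-k)$-average, and set $q(f):=\int\psi Q_*$. This is an invariant distribution, and $|q(f)|\leq C\sqrt E\|f\|_{C^N}$. By \eqref{eq:basic} and \eqref{eq:ambiguity}, any other profile $\psi'$ with $\hat\psi'=\hat\psi$ satisfies $\int\psi'Q_*=q(f)+O(E\|\psi'\|_{C^N})$.

The chain rule gives
\[
\Delta\big(\psi(u,F)\big)=(\mathcal L\psi)(u,F)+O(\|\psi\|_{C^2}|Q|),
\]
where $\mathcal L:=\partial_a\partial_a+2y^a\partial_a\partial_t+2t\partial_t^2+n\partial_t$ satisfies $\widehat{\mathcal L\psi}=\Delta\hat\psi$. Multiply by $Q_*$, integrate by parts, and use \eqref{eq:basic}. We get $|q(\Delta f)|\leq CE\|f\|_{C^N}$.

Subtract from $q$ the Newtonian potential of a radial cutoff of $\Delta q$. The result is invariant, and it is harmonic on a fixed neighborhood of $\overline B_5(0)$. It satisfies \eqref{eq:push}, and it is bounded by $C\sqrt E$ by interior estimates.

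\emph{Step 2: vanishing at the origin.} For a harmonic function $h$ and a radial weight $\hat\chi$ we have
\begin{equation}\label{eq:mean}
\int\hat\chi h=h(0)\int\hat\chi,\qquad\int\hat\chi y^ah=\partial_ah(0)\int\hat\chi\,(y^1)^2.
\end{equation}
Together with \eqref{eq:normal}, this gives $h_{ab}(0),h_a(0)=O(E)$. By invariance, it remains to bound the matrix $S_{ab}:=\partial_ah_b(0)$.

Let $\chi$ and $\zeta$ be smooth functions of $t$ that vanish for $t\geq2$. We test $\Delta u^b=0$ against $u^a\chi(F)$, and $\Delta F=n$ against $u^au^b\zeta(F)$. Since $\|Q_0\|_{L^1}\leq CE$, we obtain
\begin{align}
\int\Big(\chi\,(\delta_{ab}+Q_{ab})+\chi'u^a(u^b+Q_b)\Big)&=0,\label{eq:I}\\
\int\Big(\big((n+2)\zeta+2F\zeta'\big)u^au^b+\zeta\,(u^aQ_b+u^bQ_a)\Big)&=O(E).\label{eq:II}
\end{align}
Take $\chi'=\chi_0$. The antisymmetric part of \eqref{eq:I}, together with \eqref{eq:push} and \eqref{eq:mean}, gives $S_{ab}-S_{ba}=O(E)$.

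Next take $\zeta=\chi_0$ and $\chi'=(n+2)\zeta+2t\zeta'$. On $\R^n$ the two identities hold exactly, with $Q=0$. They show that $\int\widehat{\chi'}(y^1)^2=0$ and $\int\hat\chi=0$. Hence $\int\chi=O(E)$ by \eqref{eq:radial} and Lemma \ref{lem:Poisson}. By \eqref{eq:push} and \eqref{eq:mean}, the integrals $\int\chi Q_{ab}$ and $\int\chi'u^aQ_b$ are $O(E)$ as well. So \eqref{eq:I} gives $\int\chi'u^au^b=O(E)$, and then \eqref{eq:II} gives $S_{ab}+S_{ba}=O(E)$.
\end{proof}

For $0<\theta\leq1$ put $\psi^\theta:=\psi(u/\theta,F/\theta^2)$. By a \emph{linear term} we mean a function
\[
\Lambda(\theta)=\theta^{-n}\int\big(\psi_{ab}^\theta Q_{ab}+\theta^{-1}\psi_a^\theta Q_a\big),
\]
where the profiles $\psi_{ab},\psi_a$ vanish for $t\geq12$ and depend only on $n$ and $k$.

\begin{corollary}\label{cor:linear}
Given a linear term $\Lambda$ and an integer $J\geq1$, there is a polynomial $P$ of degree less than $J$ such that $P(0)=0$ and
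\[
|\Lambda(\theta)-P(\theta)|\leq C_J\big(\theta^J\sqrt E+\theta^{-N}E\big)\qquad\text{for }0<\theta\leq1.
\]
The exponent $N$ does not depend on $J$.
\end{corollary}

\begin{proof}
By \eqref{eq:push} and a change of variables,
\[
\Lambda(\theta)=\int_{\R^n}\big(\hat\psi_{ab}(z)h_{ab}(\theta z)+\theta^{-1}\hat\psi_a(z)h_a(\theta z)\big)\,\d z+O(\theta^{-N}E).
\]
Expand $h_{ab}$ and $h_a$ at the origin. By the last assertion of Lemma \ref{lem:harmonic}, the coefficients of $\theta^{-1}$ and $\theta^0$ are $O(E)$.
\end{proof}

The next lemma computes the volume ratio from any part of the space. We will use it with a part that stays away from the singular set.

\begin{lemma}\label{lem:volume}
Let $\varphi$ be a profile that depends only on $n,k$ and vanishes for $t\geq3$. There is a linear term $\Lambda$ such that
\[
\theta^{-n}\int\varphi^\theta=\V(x,1)\int_{\R^n}\hat\varphi+\Lambda(\theta)+O(\theta^{-N}E)\qquad\text{for }0<\theta\leq1.
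\]
\end{lemma}

\begin{proof}
Choose $\chi(t)$, constant for $t\leq1$ and zero for $t\geq3$, with $\int\hat\chi=\int\hat\varphi$. Testing $\Delta F=n$ against $\chi^\theta$ gives
\[
\frac{\d}{\d\theta}\Big(\theta^{-n}\int\chi^\theta\Big)=\theta^{-n-3}\int(\chi')^\theta Q_0=O(\theta^{-n-3}E).
\]
Together with \eqref{eq:radial} and Lemma \ref{lem:Poisson} at $\theta=1$, this proves the formula for $\chi$, with $\Lambda=0$.

The function $\hat\varphi-\hat\chi$ has integral zero, so it is the divergence of a smooth vector field supported in $B_3(0)$. After averaging over $O(n-k)$, this field has the form $\hat\psi_a\partial_a+\hat\psi_0z$, for profiles $\psi_a,\psi_0$ that vanish for $t\geq12$. On $X$ we have
\begin{align*}
\dv(\psi_a\nabla u^a+\psi_0\nabla F)={}&\partial_b\psi_a(\delta_{ab}+Q_{ab})+(\partial_t\psi_a+\partial_a\psi_0)(u^a+Q_a)\\
&+\partial_t\psi_0(2F+Q_0)+n\psi_0.
\end{align*}
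By \eqref{eq:ambiguity}, the terms without $Q$ add up to $\varphi-\chi+O(|Q|^2)$. We apply this identity to $u/\theta$ and $F/\theta^2$ in the metric $\theta^{-1}\d$, and integrate. The left-hand side integrates to zero, and the terms containing $Q_{ab}$ or $Q_a$ form a linear term. The remaining errors are $O(\theta^{-N}E)$ by \eqref{eq:basic}.
\end{proof}

\subsection{The level sets in the regular region}
For a metric $h$ on a closed $l$-manifold, define
\begin{equation}\label{eq:EH}
\I(h):=\frac1{2(l-1)\vol(\mathbb S^l)}\int\big(\Scal_h-(l-1)(l-2)\big)\,\d\!\vol_h.
\end{equation}
If $\R^k\times C(Y)$ is a tangent cone at $x$, then $\Ric(g_Y)=(l-1)g_Y$. Thus
\begin{equation}\label{eq:density}
\I(g_Y)=\vol(Y)/\vol(\mathbb S^l)=\Theta(x).
\end{equation}
The tangent cones at $x$ that split $\R^k$ form a compact set. Since $x\in\A_k$, their cross-sections $Y$ are all smooth, and by Setting \ref{setting} they form a compact family in the $C^{1,\alpha}$ topology. Up to diffeomorphism, this family is therefore covered by finitely many of the neighborhoods given by Lemma \ref{lem:EH}. We let $\gamma_0(x)$ be the smallest of the corresponding exponents, and $\gamma_0(x):=1$ if the family is empty.

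\begin{lemma}\label{lem:slices}
There are a linear term $\Lambda$ and an integer $N=N(n)$ with the following property. Let $J\geq N$, let $E$ be small depending on $J$, and let $E^{1/(2J)}\leq\theta\leq JE^{1/(2J)}$. Then
\[
|W(x,1)-\Lambda(\theta)|\leq C(\theta^{-N}E)^{\gamma_0(x)}.
\]
\end{lemma}

\begin{proof}
In the first three steps we use the metric $\theta^{-1}\d$, and we write $u,F$ for $u/\theta,F/\theta^2$. If $N$ is large enough, then $|\Ric|\leq E'$ and \eqref{eq:basic} holds with $E'$ in place of $E$, where $E':=\theta^{-N}E\leq\sqrt E$.
\smallskip

\emph{Step 1: the fibration.} Consider any sequence of configurations at $x$ with $E\to0$. Then $\theta\to0$, and the rescaled spaces subconverge to a tangent cone at $x$. By the last claim of Lemma \ref{lem:Poisson}, $F$ converges locally uniformly to $\rho$. The $u^a$ are uniformly Lipschitz, and they are locally bounded because $u^a=\langle\nabla u^a,\nabla F\rangle-Q_a$. So they subconverge to harmonic functions with orthonormal gradients that satisfy $u^a=\langle\nabla u^a,\nabla\rho\rangle$. By the splitting theorem the limit is $\R^k\times C(Y)$, with $u$ the projection to $\R^k$. Here $Y$ is smooth since $x\in\A_k$.

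Put $s:=(2F-|u|^2)^{1/2}$ where this is defined, and $U:=\{|u|<1,\ 1<s<2\}$. On a neighborhood of $\overline U$ the metrics converge in $C^{1,\alpha}$. They are bounded in $W^{2,p}$ in harmonic coordinates, and $u,F$ are bounded in $C^{3,\alpha}$ in these coordinates, for all $p<\infty$ and $\alpha<1$.

It follows that, for small $E$, the map $(u,s)$ fibers $U$ over $\{|y|<1\}\times(1,2)$. Moreover, on each fiber $L$ the metric $h:=s^{-2}g|_L$ lies in one of the neighborhoods chosen above. By Fubini's theorem $h\in W^{2,p}$ for almost every fiber. We fix $p:=2n$.
\smallskip

\emph{Step 2: the fibers are almost Einstein.} Let $\phi$ be one of $\phi_0:=F$ and $\phi_a:=u^a$. Since $\Delta\phi$ is constant, commuting derivatives gives, in the weak sense,
\[
\Delta T_\phi=\Rm*T_\phi+\nabla(\Ric*\nabla\phi)+\Ric*\Hess\phi.
\]
The curvature is bounded in every $L^{q}$, $q<\infty$, near $\overline U$. So elliptic estimates, \eqref{eq:basic} and \eqref{eq:Bochner} give
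\[
\|T\|_{W^{1,p}(U)}+\|Q\|_{C^1(U)}\leq C\sqrt{E'}.
\]
The normal space of a fiber is spanned by the $\nabla\phi_i$, $0\leq i\leq k$. Let $G^{ij}$ be the inverse of their Gram matrix, so that $G^{00}=s^{-2}+O(|Q|)$. Write $c_i,T_i$ for $c_{\phi_i},T_{\phi_i}$. The second fundamental form $\mathrm{II}$ and the Ricci identity read
\begin{equation}\label{eq:Codazzi}
\langle\mathrm{II},\nabla\phi_i\rangle=-(c_ig+T_i)|_L,\qquad\Rm(\cdot,\cdot)\nabla\phi_i=\d^\nabla T_i,
\end{equation}
where $\d^\nabla$ is the antisymmetrized covariant derivative. The Gauss equation then yields
\[
|\Ric_h-(l-1)h|\leq C\big(|Q|+|T|+|\nabla T|+E'\big).
\]

Fix a smooth function $\eta\geq0$ with compact support in $\{|y|<1\}\times(1,2)$ and with integral one. By Lemma \ref{lem:EH}, \eqref{eq:density} and H\"older's inequality,
\begin{equation}\label{eq:average}
\Big|\int\eta(y,s)\,\I(h)\,\d y\,\d s-\Theta(x)\Big|\leq C(E')^{\gamma_0(x)}.
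\end{equation}

\emph{Step 3: the first order part of the functional.} Let $H:=\tr\mathrm{II}$, and let $\nu_i$ be an orthonormal normal frame. Then
\[
s^{-2}\Scal_h=|H|^2-|\mathrm{II}|^2+\sum_{i,j}\Rm(\nu_i,\nu_j,\nu_j,\nu_i)+O(E'),
\]
and by \eqref{eq:Codazzi}
\[
|H|^2-|\mathrm{II}|^2=l(l-1)G^{00}+2(l-1)G^{0i}\tr_LT_i+O(|T|^2).
\]

We claim that all first order terms here can be expressed through $Q$. Let $D_i$ denote differentiation along $\nabla\phi_i$. Since $T_i$ is trace-free, we have $\tr_LT_i=-G^{jm}T_i(\nabla\phi_j,\nabla\phi_m)$. By \eqref{eq:Bochner},
\[
2T_i(\nabla\phi_j,\nabla\phi_m)=D_jQ(\phi_i,\phi_m)+D_mQ(\phi_i,\phi_j)-D_iQ(\phi_j,\phi_m).
\]
By \eqref{eq:Codazzi}, the curvature term involves only the normal components of $\nabla T$. These are
\[
(\nabla_{\nabla\phi_i}T)(\nabla\phi_j,\nabla\phi_m)=D_i\big(T(\nabla\phi_j,\nabla\phi_m)\big)-c_jT(\nabla\phi_i,\nabla\phi_m)-c_mT(\nabla\phi_j,\nabla\phi_i),
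\]
up to $O(|T|^2)$. Finally, $G^{ij}$ and the Jacobian $\mathrm{Jac}$ of $(u,s)$ are universal smooth functions of $(u,F,Q)$, and $\mathrm{Jac}=1$ when $Q=0$. Altogether,
\[
\big(\Scal_h-(l-1)(l-2)\big)\,\mathrm{Jac}=2(l-1)+\ell+O\big(|Q|^2+|T|^2+|\nabla T|^2+E'\big).
\]
Here $\ell$ is a linear combination of $Q$, $D_iQ$ and $D_iD_jQ$, whose coefficients are universal smooth functions of $(u,F)$. This proves the claim.

Multiply the last identity by $\varphi:=\eta(u,s)s^{-l}/\vol(\mathbb S^l)$, and integrate over $U$. Note that $\varphi$ is a profile as in Lemma \ref{lem:volume}, with $\int\hat\varphi=1$. We remove the derivatives in $\ell$ by integrating by parts. The fields $\nabla\phi_i$ have constant divergence, and applying $D_i$ to a profile gives a profile up to $O(|Q|)$. So this only creates errors of size $O(E')$. The terms containing $Q_0$ are $O(E')$ too. By the coarea formula, we conclude that
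\[
\int\eta\,\I(h)\,\d y\,\d s=\int\varphi+\int\big(\psi_{ab}Q_{ab}+\psi_aQ_a\big)+O(E'),
\]
for universal profiles $\psi_{ab},\psi_a$ supported in the support of $\varphi$.
\smallskip

\emph{Step 4.} We now undo the rescaling by $\theta$. The second integral on the right becomes a linear term. By Lemma \ref{lem:volume}, the first one equals $\V(x,1)$ plus a linear term, up to $O(\theta^{-N}E)$. Comparing with \eqref{eq:average} proves the lemma.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:Loj}}
Let $J$ be large, and put $\theta:=E^{1/(2J)}$, so that $\theta^J\sqrt E=E$. By Lemma \ref{lem:slices} and Corollary \ref{cor:linear}, there is a polynomial $P$ of degree less than $J$ such that $P(0)=0$ and
\[
|W(x,1)-P(m\theta)|\leq C_J(\theta^{-N}E)^{\gamma_0(x)},\qquad m=1,\dots,J.
\]
By Lagrange interpolation there are numbers $\lambda_1,\dots,\lambda_J$, depending only on $J$, such that $\sum\lambda_m=1$ and $\sum\lambda_mP(m\theta)=P(0)=0$. Hence
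\[
W(x,1)\leq C_JE^{\gamma_0(x)(1-\frac N{2J})}.
\]
Since $N$ does not depend on $J$, we can choose $J$ so that the exponent exceeds $\gamma$. The last assertion of the theorem follows from the last assertion of Lemma \ref{lem:EH}. \qed

\section{Decay of the volume ratio outside a small set}\label{sec:decay}

We now turn the $(k+1)$-point inequality into a rate of convergence at individual points.

\begin{prop}\label{prop:decay}
There is a set $Z_k$ with $\dim_{\mathrm H}Z_k\leq k-1$ such that, for every $x\in\A_k\setminus Z_k$,
\[
W(x,r)=O(|\log r|^{-\beta})\quad\text{as }r\to0,\qquad\text{for all }\beta<\frac{\gamma_0(x)}{1-\gamma_0(x)}.
\]
In particular this holds for some $\beta>1$, and it holds for all $\beta$ if $\gamma_0(x)=1$.
\end{prop}

\begin{proof}
Fix a rational $\gamma\in(\frac12,1)$ and a number $s>k-1$. It is enough to show that, at $\mathcal H^s$-almost every $x\in\A_k$ with $\gamma_0(x)>\gamma$, the estimate holds for all $\beta<\gamma/(1-\gamma)$.

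By doubling, a set of diameter at most $r\leq1$ is a union of at most $(C_n/\tau)^n$ sets of diameter at most $\tau r$. Choose $0<\tau\leq1/100$, and then $\eta>0$, so that
\begin{equation}\label{eq:tau}
2(5/\tau)^{k-1}\tau^s\leq\tfrac14,\qquad(C_n/\tau)^{n\eta}\leq2.
\end{equation}
Let $\sigma$ be given by Lemma \ref{lem:thin}, and put $r_j:=\tau^j$. The points under consideration form a countable union of bounded sets $A$ with the following two properties:
\begin{itemize}
\item Theorem \ref{thm:Loj} holds at all points of $A$, for these $\gamma$ and $\sigma$, with a single constant $C_0$;
\item for some $j_0\geq1$ we have $e(\cdot,r_j)\leq\sigma$ on $A$ for all $j\geq j_0$.
\end{itemize}
We fix one such set $A$.
\smallskip

\emph{Step 1: bad points are not independent.} Call an index $j\geq j_0$ \emph{good} for $x\in A$ if
\[
W(x,r_j)\leq C_0\,e(x,r_j)^\gamma.
\]
Let $A_j$ be the set of points of $A$ for which $j$ is not good. Suppose that $k+1$ points of $A_j$ were $\sigma$-independent at scale $r_j$. Let $x$ be the one with the largest value of $e(\cdot,r_j)$. By Theorem \ref{thm:Loj}, the index $j$ is good for $x$, which is a contradiction.

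Hence Lemma \ref{lem:thin} applies. Every subset of $A_j$ of diameter at most $r_j$ is a union of at most $(5/\tau)^{k-1}$ sets of diameter at most $r_{j+1}$.
\smallskip

\emph{Step 2: most points have many good scales.} Let $I\subset\{j_0,\dots,J\}$ have at most $\eta J$ elements. Consider the set of points of $A$ whose good indices up to $J$ are exactly those in $I$. We subdivide it one scale at a time, using Step 1 when $j\notin I$ and doubling when $j\in I$. This covers it by at most
\[
C(5/\tau)^{(k-1)J}(C_n/\tau)^{n\eta J}
\]
sets of diameter at most $r_J$, where $C$ does not depend on $J$ or $I$. There are at most $2^J$ choices of $I$. So, by \eqref{eq:tau}, the set of points of $A$ with at most $\eta J$ good indices up to $J$ has $s$-dimensional Hausdorff content at most $C2^{-J}$.

This is summable in $J$. Therefore $\mathcal H^s$-almost every $x\in A$ has more than $\eta J$ good indices up to $J$, for all large $J$.
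\smallskip

\emph{Step 3: decay.} Fix such a point $x$, and put $w_j:=W(x,r_j)+r_j^2$. This sequence is decreasing. Since $100r_j\leq r_{j-1}$, we have $e(x,r_j)\leq w_{j-1}-w_j$. Thus, at good indices,
\[
w_j^{1/\gamma}\leq C(w_{j-1}-w_j).
\]
For large $J$, at least $\eta J/2$ good indices lie in $(\eta J/2,J]$. Summing over them gives
\[
J\,w_J^{1/\gamma}\leq Cw_{\lfloor\eta J/2\rfloor}.
\]
Consequently $w_J=O(J^{-\beta})$ implies $w_J=O(J^{-\gamma(\beta+1)})$. Starting from $\beta=0$, these exponents increase to $\gamma/(1-\gamma)$. The result follows from the monotonicity of $W(x,\cdot)$.
\end{proof}

\section{The proofs of the main theorems}

\subsection{From decay to uniqueness}
At the scales that are not good we have no information on the regularity of the nearby cones. We therefore need a uniqueness criterion that makes no use of it.

\begin{prop}\label{prop:unique}
Let $(X,\d,\Hn)$ be an $\RCD(-K,n)$ space, and suppose that $W(x,r)=O(|\log r|^{-\beta})$ for some $\beta>1$. Then the tangent cone at $x$ is unique. Moreover, the pointed Gromov--Hausdorff distance between its unit ball and $(\overline B_r(x),r^{-1}\d,x)$ is $O(|\log r|^{-c(\beta-1)})$, where $c=c(n)>0$.
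\end{prop}

\begin{proof}
Let $X_r$ be the space $(\overline B_r(x),r^{-1}\d,x)$, equipped with the probability measure proportional to $(1-r^{-2}\d(x,\cdot)^2)_+\Hn$. We use a pointed version of the distortion distance of \cite{Memoli}:
\begin{align*}
\mathsf D(X_r,X_{r'}):=\inf_\pi\Big(&\iint\Big|\frac{\d(y,z)}r-\frac{\d(y',z')}{r'}\Big|\,\d\pi(y,y')\,\d\pi(z,z')\\
&+\int\Big|\frac{\d(x,y)}r-\frac{\d(x,y')}{r'}\Big|\,\d\pi(y,y')\Big).
\end{align*}
The infimum is over couplings of the two measures. By gluing couplings, we see that $\mathsf D$ satisfies the triangle inequality.
\smallskip

\emph{Step 1.} We claim that there is $t_0>0$ such that, for small $r$,
\begin{equation}\label{eq:step}
\mathsf D(X_r,X_{\exp(-t)r})\leq C\sqrt{e(x,r)},\qquad0\leq t\leq t_0.
\end{equation}
Put $E:=e(x,r)$, rescale so that $r=1$, and let $F$ be as in Lemma \ref{lem:Poisson}. Write $\d_y:=\d(y,\cdot)$. Then
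\begin{equation}\label{eq:segment}
\iint_{B_2(x)\times B_2(x)}\big|\langle\nabla F,\nabla\d_z\rangle(y)+\langle\nabla F,\nabla\d_y\rangle(z)-\d(y,z)\big|\leq C\int_{B_6(x)}|T_F|\leq C\sqrt E.
\end{equation}
Indeed, the expression inside the absolute value is the integral of $T_F(\dot\gamma,\dot\gamma)$ along the unit speed geodesic $\gamma$ from $y$ to $z$. So the first inequality is the segment inequality of \cite{CC96}; for $\RCD$ spaces see \cite{GT} and \cite[Section 3]{Deng}. The second inequality follows from Lemma \ref{lem:Gram}.

Cut $F$ off outside $B_8(x)$, and let $\Phi_t$ be the regular Lagrangian flow \cite{AT} of $-\nabla F$. It has bounded speed and bounded compression. For a fixed small $t_0$, it maps $B_1(x)$ into $B_2(x)$ for $t\leq t_0$. We differentiate $\d(\Phi_ty,\Phi_tz)$ and $\rho(\Phi_ty)$ along the flow, as in \cite[Section 3]{Deng}. Using \eqref{eq:segment} and Lemma \ref{lem:Poisson}, we get
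\begin{align*}
\iint_{B_1(x)\times B_1(x)}\big|\d(\Phi_ty,\Phi_tz)-\exp(-t)\d(y,z)\big|&\leq C\sqrt E,\\
\int_{B_1(x)}\big|\rho\circ\Phi_t-\exp(-2t)\rho\big|&\leq CE.
\end{align*}

The functions $f_t:=\exp(nt)(1-2\exp(2t)\rho)_+$ satisfy
\[
|\partial_tf_t-\dv(f_t\nabla F)|\leq C|\nabla(F-\rho)|\,\mathbf 1_{B_1(x)}.
\]
By Duhamel's formula for the continuity equation, $(\Phi_t)_*(f_0\Hn)$ is within $CE$ of $f_t\Hn$ in total variation. After normalization, $f_0\Hn$ and $f_t\Hn$ are the measures of the two spaces in \eqref{eq:step}. So we obtain a coupling of them by changing the plan induced by $\Phi_t$ on a part of mass $O(E)$. This proves \eqref{eq:step}.
\smallskip

\emph{Step 2.} Put $s_i:=\exp(-it_0)$. By monotonicity and telescoping,
\[
\sum_{i=m}^{2m}e(x,s_i)\leq Cm^{-\beta}.
\]
The Cauchy--Schwarz inequality gives $\sum_{i=m}^{2m}\sqrt{e(x,s_i)}\leq Cm^{(1-\beta)/2}$. Summing over dyadic blocks and using \eqref{eq:step}, we find
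\[
\mathsf D(X_r,X_{r'})\leq C|\log r|^{(1-\beta)/2}\qquad\text{for all }r'\leq r.
\]

\emph{Step 3.} It remains to bound the pointed Gromov--Hausdorff distance by a power of $\mathsf D$. Let $\pi$ be an optimal coupling, and let $0<\delta<1$. In both spaces every $\delta$-ball has measure at least $c\delta^{n+1}$, and $C\delta^{-n}$ such balls cover the space. For a suitable $c'>0$, the pairs $(y,y')$ with
\[
\pi\big(B_\delta(y)\times B_\delta(y')\big)\geq c'\delta^{2n+1}
\]
therefore form a correspondence. By the definition of $\mathsf D$, it distorts mutual distances, and distances to the base point, by at most $4\delta+C\delta^{-4n-2}\mathsf D$. Taking $\delta=\mathsf D^{1/(4n+3)}$, we see that the $X_r$ are Cauchy as $r\to0$, with the stated rate. A metric cone is determined by its pointed unit ball, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
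Remove from $\A_k$ the set $Z_k$, and also the points at which no tangent cone splits $\R^k$. Both sets have dimension at most $k-1$. At the remaining points, Propositions \ref{prop:decay} and \ref{prop:unique} apply.
\end{proof}

\subsection{The top stratum}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite{CN15}, the singular set of a tangent cone of $X$ has dimension at most $n-4$. Hence $\A_{n-4}=X$. From here on we use only this fact and Setting \ref{setting}.

Put $k:=n-4$. The cross-sections $Y$ are three-dimensional Einstein manifolds, so they are of the form $\mathbb S^3/\Gamma$, and $\gamma_0\equiv1$. Let $Z$ be the set removed in the previous proof. Items (1) and (2) follow from Propositions \ref{prop:decay} and \ref{prop:unique}.

We now prove (3). By (2), $\mathcal S\setminus Z$ is a countable union of sets $A$ of the following kind. The group $\Gamma$ is the same at all points of $A$, and the distance in (2) is at most $|\log r|^{-4}$ for all $x\in A$ and $r\leq r_A$. Choose a large number $L$, and then a small $r_0$ depending on $L$ and $A$. We write $o(1)$ for quantities that are made arbitrarily small by these choices. After subdividing, we may assume that $A$ has diameter at most $r_0/L^2$.

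Compare the ball of radius $4r_0$ about one point of $A$ with the cone. Choose points $z_{\pm a}$, $1\leq a\leq k$, that correspond to $\pm r_0$ times the standard basis vectors of $\R^k\times\{o\}$. We will show that $(\d(\cdot,z_1),\dots,\d(\cdot,z_k))$ is $(1+o(1))$-biLipschitz on $A$.

Let $x,x'\in A$ and $\delta:=\d(x,x')>0$. Let $\gamma_{\pm a}$ and $\gamma'_{\pm a}$ be unit speed minimizing geodesics from $x$ and $x'$ to $z_{\pm a}$. We use the following consequence of the cosine law. In a metric cone, let $|w|=1$ and $\frac12\leq\lambda\leq1$. If $|w'|=\lambda+O(\kappa)$ and $\d(w,w')=1-\lambda+O(\kappa)$, then $\d(w',\lambda w)=O(\sqrt\kappa)$.

Let $\alpha_1,\alpha_2$ be any two of our geodesics. Applying this observation at scale $t$ about $x$, we get
\[
\Big|\frac{\d(\alpha_1(t),\alpha_2(t))}t-\frac{\d(\alpha_1(\lambda t),\alpha_2(\lambda t))}{\lambda t}\Big|\leq C\big(|\log t|^{-4}+\delta/t\big)^{1/2}
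\]
for $L\delta\leq t\leq r_0/2$. The sum of these errors over dyadic values of $t$ is $o(1)$. So, up to $o(1)$, the normalized mutual distances of the geodesics are the same at $t=L\delta$ as at $t=r_0/2$.

Now rescale so that $\delta=1$, and identify $B_{4L}(x)$ with a ball in $\R^k\times\R^4/\Gamma$. The error in this identification is as small as we wish, depending on $L$. Since $\Gamma$ is nontrivial and acts freely, $\mathbb S^3/\Gamma$ has diameter less than $\pi$. So all lines through the vertex lie in $\R^k\times\{o\}$. Hence there is an orthonormal basis $f_1,\dots,f_k$ of $\R^k$ such that $\gamma_{\pm a}(L)$ and $\gamma'_{\pm a}(L)$ are both within $o(1)L$ of $(\pm Lf_a,o)$.

We have $\V(x',\cdot)\leq1/|\Gamma|\leq\frac12$ at all scales. By volume convergence, $x'$ is therefore within $o(1)$ of a point $(w,o)$ with $|w|=1$. Computing in the cone, we find
\begin{align*}
\d(x',z_a)-\d(x,z_a)&\leq\d(x',\gamma_a(L))-L=-\langle w,f_a\rangle+o(1),\\
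\d(x,z_a)-\d(x',z_a)&\leq\d(x,\gamma'_a(L))-L=\langle w,f_a\rangle+o(1).
\end{align*}
Thus $\sum_a|\d(x,z_a)-\d(x',z_a)|^2=1+o(1)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RCD}]
Consider a small ball in $X$ with almost Euclidean volume. By \cite[Proposition 4.4]{AS} and its proof, it has biLipschitz harmonic coordinates near its center. In these coordinates the metric is uniformly bounded in $C^{1,\alpha}$, and the equation for the Ricci curvature holds weakly across $\Sigma$. Elliptic regularity gives $W^{2,p}$ bounds for all $p$. So $X$ is as in Setting \ref{setting}.

Let $X'$ be an iterated tangent cone of $X$. The Assouad bound is scale invariant. Hence $\Sigma$ subconverges, in the blow-up, to a closed set $\Sigma'\subset X'$ of dimension less than $n-2$. Outside $\Sigma'$, the space $X'$ is locally a limit of smooth manifolds with bounded Ricci curvature, and there its singular set has dimension at most $n-4$ by \cite{CN15}. So the singular set of $X'$ has dimension less than $n-2$. If $X'=\R^{n-3}\times C(Y)$, it follows that $Y$ is smooth, and thus $Y$ is $\mathbb S^2$ or $\mathbb{RP}^2$. Therefore $\A_{n-3}=X$, and the first claim follows from Theorem \ref{thm:general}.

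If $\Sigma$ has codimension greater than $3$, the same dimension count excludes $\mathbb{RP}^2$. Suppose instead that $X\setminus\Sigma$ is orientable. An orientation reversing loop in the regular part of $\R^{n-3}\times C(\mathbb{RP}^2)$ would give one in the regular part of $X$. That loop could be moved off $\Sigma$, so $\mathbb{RP}^2$ is again excluded.

In both cases, every iterated tangent cone that splits $\R^{n-3}$ is Euclidean. This means that $\A_{n-4}=X$, and the proof of Theorem \ref{thm:main} applies.
\end{proof}

\appendix

\section{The {\L}ojasiewicz inequality on a closed manifold}

The following is a form of Simon's inequality \cite{Simon83} for the functional \eqref{eq:EH}; compare \cite{CM}. We include the argument because our metrics are only of class $W^{2,p}$.

\begin{lemma}\label{lem:EH}
Let $(Y^l,g_Y)$ be a closed manifold with $\Ric(g_Y)=(l-1)g_Y$ and $l\geq2$. Let $0<\alpha<1$ and $l<p<\infty$. There are $\gamma_0\in(\frac12,1]$ and $\varepsilon,C>0$ such that every $W^{2,p}$ metric $h$ with $\|h-g_Y\|_{C^{1,\alpha}}<\varepsilon$ satisfies
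\[
|\I(h)-\I(g_Y)|\leq C\|\Ric_h-(l-1)h\|_{L^p}^{2\gamma_0}.
\]
If $g_Y$ has constant curvature, we can take $\gamma_0=1$.
\end{lemma}

\begin{proof}
For $l=2$ the functional is constant by the Gauss--Bonnet theorem, so let $l\geq3$. Put $R:=\Ric_h-(l-1)h$. Since $|\I(h)|\leq C(1+\|R\|_{L^p})$, we may assume that $\|R\|_{L^p}$ is small.

We first fix the gauge, as in \cite{Ebin}. The operator $V\mapsto\dv(\mathcal L_Vg_Y)$ is elliptic, and its kernel and cokernel are the Killing fields. The implicit function theorem gives a diffeomorphism $\Phi$, close to the identity in $C^{2,\alpha}$, for which $\dv_{\Phi^*g_Y}h$ is dual to a Killing field of $g_Y$. This divergence is orthogonal to the nearby Killing fields of $\Phi^*g_Y$, so it vanishes. By elliptic regularity $\Phi\in W^{3,p}$.

We may thus assume that $w:=h-g_Y$ is divergence-free. On such tensors, the principal part of the linearized Ricci operator is $-\frac12(\Delta w+\Hess\tr w)$, which is elliptic. It follows that $w$ is small in $W^{2,p}$.

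On the Banach space of divergence-free $W^{2,p}$ tensors, $\I$ is analytic near $w=0$. Its gradient is an analytic map into the divergence-free $L^p$ tensors. The first variation of $\I$ is given by a multiple of $R-\frac12(\tr R)h$, so this gradient has norm at most $C\|R\|_{L^p}$. The Hessian at $w=0$ is formally self-adjoint, and by the ellipticity just noted it is Fredholm of index zero. Under these hypotheses, the {\L}ojasiewicz--Simon inequality of \cite{FM} states that
\[
|\I(h)-\I(g_Y)|^\vartheta\leq C\|R\|_{L^p}\qquad\text{for some }\vartheta\in[\tfrac12,1).
\]
We set $\gamma_0:=1/(2\vartheta)$.

A spherical space form has no infinitesimal Einstein deformations \cite[Chapter 12]{Besse}. In that case the Hessian is invertible, and so $\|w\|_{W^{2,p}}\leq C\|R\|_{L^p}$. Since $g_Y$ is a critical point, Taylor's formula gives the inequality with $\gamma_0=1$.
\end{proof}

\end{document}
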